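\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{setup}[thm]{Set-up}
\numberwithin{equation}{section}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\M}{{\mathbb M}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\W}{{\mathbb W}}
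\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Alb}{{\rm Alb}}

\title[Rigidity for families of irregular manifolds]
{Rigidity for families of manifolds with globally generated cotangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Consider a smooth family of canonically polarized manifolds over a complex curve, whose general fibre has a globally generated cotangent bundle or a birational Albanese map. We show that the family is rigid unless the fibres have, up to \'etale coverings, a constant direct factor. This gives the finiteness part of the geometric Shafarevich conjecture for these manifolds. For families of maximal variation whose general fibre has a very ample cotangent bundle we prove that the logarithmic cotangent bundle of the base is big, which answers a question of Viehweg and Zuo.
\end{abstract}
\maketitle

\section*{Introduction}
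\renewcommand{\thethm}{\arabic{thm}}

Let $U$ be a smooth connected complex curve and let $f:V\to U$ be a smooth projective family of canonically polarized $n$-folds. A deformation of $f$ is a family $\sV\to U\times T$ of the same kind, with $T$ a smooth connected curve, whose restriction to $U\times\{t_0\}$ is $V$ for some $t_0\in T$. One calls $f$ rigid if for every deformation all the restrictions to $U\times\{t\}$ are isomorphic to $V$ over $U$.

For $n=1$ Parshin \cite{Par} and Arakelov \cite{Ara} proved Shafarevich's conjecture: there are only finitely many non-isotrivial families of a given genus over $U$. They showed that these families fall into finitely many deformation types, and that each of them is rigid. By Kov\'acs and Lieblich \cite{KL} the first statement holds for all $n$. The second one fails, since one can multiply a family by a fixed manifold which has moduli. So what remains open in higher dimension is to describe the non-rigid families (see \cite[I.1]{Zuo2} and \cite{CHSZ}). In particular, Viehweg's rigidity conjecture, as stated in \cite[Conjecture 1.5]{Pat}, predicts that a non-isotrivial family is rigid if its fibres have ample cotangent bundle.

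The rigidity criteria we know of are conditions on the way the family varies. They ask that the iterated Kodaira--Spencer map is non-zero (\cite{Kov}, \cite{VZ3}), that the monodromy is large (see \cite{Fal}, \cite{ELT}), or that the family is a tower of curve fibrations of maximal variation \cite{Pat}. In this note we determine the source of non-rigidity for a class of fibres which includes all smooth subvarieties of general type in abelian varieties.

\begin{definition}\label{in.1} \
\begin{enumerate}
\item[i.] A canonically polarized manifold $F$ satisfies the condition (A) if its Albanese map is unramified, i.e. if $\Omega^1_F$ is globally generated, or if the Albanese map is birational onto its image.
\item[ii.] $f:V\to U$ has a constant factor if there is a manifold $G$ of positive dimension such that all but finitely many fibres $F_s$ have a finite \'etale covering of the form $G\times G_s$. Here $G_s$ may be a point.
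\end{enumerate}
\end{definition}

For $n=1$ the condition (A) always holds, and a family has a constant factor if and only if it is isotrivial. So the next result contains the theorem of Parshin and Arakelov.

\begin{theorem}\label{in.2}
Let $f:V\to U$ be a smooth family of canonically polarized manifolds without a constant factor, whose general fibre satisfies {\rm (A)}. Then $f$ is rigid. For a given curve $U$ and a given Hilbert polynomial there are only finitely many isomorphism classes of such families.
\end{theorem}

\begin{corollary}\label{in.3}
Rigidity and finiteness hold for all non-isotrivial families whose general fibre $F$ satisfies one of the following conditions:
\begin{enumerate}
\item[a.] $\Omega^1_F$ is ample and globally generated.
\item[b.] $F$ is a complete intersection of ample divisors in an abelian variety.
\end{enumerate}
\end{corollary}

Part a) is Viehweg's conjecture for globally generated cotangent bundles. The abelian variety in b) may vary with the fibre. Over number fields, finiteness theorems for hypersurfaces in abelian varieties and for certain manifolds with globally generated cotangent bundle are due to Lawrence and Sawin \cite{LS} and to Kr\"amer and Maculan \cite{KM}, the latter building on \cite{JKLM}. There Faltings' finiteness theorem allows one to fix the Albanese variety. Over function fields this reduction is not available, because there are non-rigid abelian schemes without isotrivial factors \cite{Fal}.

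Theorem \ref{in.2} follows from a description of all deformations. We write $\tilde U$ and $\tilde T$ for the universal coverings, and $F_{s,t}$ for the fibre over the image of $(s,t)$.

\begin{theorem}\label{in.4}
Let $U$ and $T$ be smooth connected affine curves, and let $V\to U\times T$ be a smooth family of canonically polarized manifolds, one of whose fibres satisfies {\rm (A)}. Then there are canonically polarized manifolds $F'_s$, for $s\in\tilde U$, and $F''_t$, for $t\in\tilde T$, possibly points, such that $F'_s\times F''_t$ is a finite \'etale covering of $F_{s,t}$ for all $s$ and $t$.
\end{theorem}

This in turn comes from a statement about arbitrary smooth projective families. For a fibre $F_b$ let $W_b$ be its image in $A_b=\Alb(F_b)$. It may be singular.

\begin{theorem}\label{in.5}
Let $U$ and $T$ be smooth connected curves, and let $f:V\to U\times T$ be a smooth projective morphism with connected fibres. Assume that $W_b$ is of general type for general $b$. Then there are a bidisc $D_U\times D_T\subset U\times T$ and subvarieties of abelian varieties $W'_s\subset A'_s$ and $W''_t\subset A''_t$, for $s\in D_U$ and $t\in D_T$, with the following property. For each $(s,t)$ in the bidisc some isogeny $A_{s,t}\to A'_s\times A''_t$ maps $W_{s,t}$ onto a translate of $W'_s\times W''_t$.
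\end{theorem}

The proof goes as follows. A general one form $\eta$ on $A_b$ has finitely many zeros on the smooth part of $W_b$. At each of them one can evaluate $\eta$ on the normal displacement of $W_b$ in the direction of $T$. In Section \ref{ab} we show that these numbers stay bounded at the boundary of $U$. The positivity of the Hodge bundle and the maximum principle then imply that they do not depend on the point of $U$ (Section \ref{ga}). In Section \ref{pr} we add up, in $A_b$, the zeros at which the numbers agree. The sum is given by an endomorphism of $A_b$ which preserves the tangent spaces of $W_b$, and this yields the splitting. The covering formed by the zeros is the conormal Gauss map, which also plays a central role in \cite{Kra}, \cite{LS} and \cite{JKLM}.\\

For bases of higher dimension the counterpart of rigidity is the bigness of the logarithmic cotangent bundle. Here a locally free sheaf $\sF$ on a projective manifold is called big if $S^\mu(\sF)\otimes\sH^{-1}$ is generically generated by global sections, for some $\mu>0$ and some ample invertible sheaf $\sH$. Viehweg and Zuo asked in \cite[Problem 1.5, c)]{VZ2} whether any condition on the cotangent bundle of the general fibre implies this property. The answer is yes.

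\begin{theorem}\label{in.6}
Let $Y$ be a projective manifold, $S$ a reduced normal crossing divisor, and $f:V\to U=Y\setminus S$ a smooth family of canonically polarized manifolds with a generically finite moduli map. Assume that $\sO_{\BP(\Omega^1_F)}(1)$ is very ample for a general fibre $F$. Then $\Omega^1_Y(\log S)$ is big.
\end{theorem}

Without a condition on $F$ it is known that some symmetric power of $\Omega^1_Y(\log S)$ contains a big subsheaf \cite[Theorem 1.4]{VZ2}. The proof of Theorem \ref{in.6}, given in Section \ref{bi}, is independent of the other sections. It applies the covering construction of \cite{VZ1} and \cite{VZ2} to fibre powers of $\BP(\Omega^1_{V/U})$.

Both arguments need global one forms on the fibres. For fibres with $\Omega^1_F$ ample which do not satisfy (A), for example simply connected ones, we do not prove Viehweg's conjecture. Nor do we know whether ``very ample'' can be replaced by ``ample'' in Theorem \ref{in.6}.

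\section{Abelian schemes over a product of curves}\label{ab}
\renewcommand{\thethm}{\arabic{section}.\arabic{thm}}

Let $f:V\to B=U\times T$ be as in Theorem \ref{in.5}. Let $Y$ be the smooth compactification of $U$, and let $\sA\to B$ be the abelian scheme with fibres $A_b$, of dimension $g$. Since we only look for one bidisc, we may replace $U$ and $T$ by finite \'etale coverings, and we may shrink $T$.

\begin{setup}\label{ab.1}
We assume that:
\begin{enumerate}
\item[i.] There is a $B$-morphism $a:V\to\sA$ which is an Albanese map on each fibre.
\item[ii.] The local monodromy of $R^1f_*\Z$ along $(Y\setminus U)\times T$ is unipotent, and $\sA$ extends to a semi-abelian scheme $\sG$ over $Y\times T$.
\item[iii.] $T$ carries a nowhere vanishing vector field $\partial_t$.
\end{enumerate}
\end{setup}

To obtain i), take a zero cycle of degree $m>0$ on the generic fibre. It defines a rational map, hence a morphism, $a_m:V\to\sA$ which on each fibre is $m$ times an Albanese map. The Albanese maps $a$ of the fibres with $m\cdot a=a_m$ form a finite \'etale covering of $B$. Every such covering is dominated by a product of coverings of $U$ and $T$. For ii) one adds a level three structure.

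We write $L$ for the relative Lie algebra of $\sA$ and $E=L^\vee=f_*\Omega^1_{V/B}$ for the Hodge bundle. The Lie algebra $\bar L$ of $\sG$ is dual to the canonical extension $\bar E$ of $E$ (see \cite[Chapter VI]{FC}). The first part of the next lemma is the well known Hodge theoretic description of non-rigid families (compare \cite{Fal} and \cite{VZ3}).

\begin{lemma}\label{ab.2}
There is a decomposition $R^1f_*\R=\V_1\oplus\V_2$ of real variations of Hodge structures, with Hodge bundles $E_1$ and $E_2$, such that:
\begin{enumerate}
\item[a.] The Hodge filtration of $\V_1$ is flat along $T$, and that of $\V_2$ is flat along $U$.
\item[b.] For each $t$ the restriction of $\bar E_1$ to $Y\times\{t\}$ is ample or zero.
\end{enumerate}
\end{lemma}

\begin{proof}
We use \cite[Proposition 1.13]{Del}. It says that each irreducible constituent of a polarized complex variation of Hodge structures carries such a variation, unique up to a shift of the bigrading, and that the isotypical decomposition respects the Hodge structures.

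An irreducible local system on $U\times T$ is an exterior product $\W\boxtimes\M$. Applying the result just quoted on $U$, on $T$ and on $B$, one finds
$$
R^1f_*\C=\bigoplus_i(\W_i\boxtimes\M_i)\otimes N_i
$$
as variations of Hodge structures, with $N_i$ constant. Only two Hodge types occur on the left. So for each $i$ one of $\W_i$ and $\M_i$ has a single Hodge type, or equivalently is unitary. Let $\V_2\otimes\C$ be the sum of the terms with $\W_i$ unitary, and $\V_1\otimes\C$ the sum of the others. Both are stable under complex conjugation, and a) holds.

A quotient bundle of $\bar E_1|_{Y\times\{t\}}$, with the zero Higgs field, is a quotient of the logarithmic Higgs bundle of $\V_1|_{U\times\{t\}}$. By \cite{Sim} its degree is non-negative, and it is zero only if the quotient comes from a unitary direct factor. There is no such factor. So all quotients have positive degree, which on a curve means ampleness.
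\end{proof}

Over a small bidisc in $B$ write $A_b=L_b/\pi_b(\Gamma)$, with a fixed lattice $\Gamma$ and an $\R$-linear isomorphism $\pi_b:\Gamma_\R\to L_b$. The holomorphic sections $b\mapsto\pi_b(\gamma)$, for $\gamma\in\Gamma_\R$, are the leaves of the Betti foliation of $\sA$ (see \cite{Mok}). Let $\vartheta$ be the projection from the tangent bundle of $\sA$ to $L$ along this foliation. It is globally defined and real analytic. It is compatible with the group law and with endomorphisms.

By Lemma \ref{ab.2}, a), over the bidisc $\V_1$ is pulled back from $U$ and $\V_2$ from $T$. We always use frames of $L_1=E_1^\vee$ and $L_2=E_2^\vee$ which are pulled back in the same way. They give coordinates $z=(z_1,z_2)$ on $L$ and dual coordinates $\eta=(\eta_1,\eta_2)$ on $E$, and $\pi_{s,t}=\pi_1(s)\oplus\pi_2(t)$. If $v$ is a tangent vector of $\sA$ at $z$ which lies over $\partial_t$, then
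\begin{equation}\label{eqab.1}
\vartheta(v)=\big(dz_1(v),\ dz_2(v)-R_t(z_2)\big),
\quad\mbox{where}\quad R_t=\partial_t\pi_2(t)\circ\pi_2(t)^{-1}.
\end{equation}
The map $R_t$ is only $\R$-linear, but it does not depend on $s$.

\begin{lemma}\label{ab.3}
Fix a continuous hermitian metric on $\bar L$. For all but finitely many $t$ there is a constant $C_t$ with the following property. At each point of $V$ over $U\times\{t\}$ there is a tangent vector $\xi$ over $\partial_t$ with $\|\vartheta(a_*\xi)\|\leq C_t$.
\end{lemma}

\begin{proof}
Extend $f$ to a projective morphism $X\to Y\times T$, with $X$ smooth and $X\setminus V$ a simple normal crossing divisor. After removing finitely many points of $T$, all strata of this divisor are smooth over $T$. By compactness the problem is local on $X$, and it is trivial near points of $V$.

Near a point of $X\setminus V$ there is a polydisc with coordinates $(w_1,\ldots,w_N,t)$ such that a local parameter on $Y$ is given by $s=w_1^{m_1}\cdots w_k^{m_k}$. The coordinate field $\xi=\partial/\partial t$ lies over $\partial_t$. The local monodromy of $\V_2$ around $s=0$ is unitary and unipotent, hence trivial. So near the image point $\V_2$ is pulled back from $T$, whereas $\V_1$ is pulled back from a punctured disc in $U$. Thus (\ref{eqab.1}) holds in frames of $\bar L_1$ and $\bar L_2$. Let $z=(z_1,z_2)$ be the multivalued lifting of $a$ to $L$ on the complement of $w_1\cdots w_k=0$.

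Over the local ring of a component of $X\setminus V$, the pullback of $\sG$ is the identity component of the N\'eron model. So near a general point of this component some multiple $m\cdot a$ extends to a section of $\sG$. There it is of the form $\exp(\ell)$ for a holomorphic section $\ell$ of $\bar L$, and
$$
m\cdot z_1=\ell_1+\pi_1(s)(\gamma_1),\qquad m\cdot z_2=\ell_2+\pi_2(t)(\gamma_2),
$$
with $(\gamma_1,\gamma_2)\in\Gamma$ locally constant and $\gamma_2$ single valued. Since $\xi(s)=0$, both $\xi(z_1)$ and $z_2$ are single valued and holomorphic near this point.

The loops around the components generate the fundamental group of the complement of $w_1\cdots w_k=0$. Hence $\xi(z_1)$ and $z_2$ are holomorphic functions on the polydisc outside of a subset of codimension two. By Hartogs' theorem they extend, and (\ref{eqab.1}) shows that $\vartheta(a_*\xi)$ is locally bounded.
\end{proof}

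\section{The Gauss map}\label{ga}

We keep the Set-up \ref{ab.1}. Let $\sW=a(V)$, and let $\sW^\circ$ be the open subset where $\sW$ is smooth over $B$. For $x\in\sW^\circ$ over $b$ we regard $T_x=T_xW_b$ as a subspace of $L_b$. Consider the conormal bundle
$$
\Lambda=\{(x,\eta)\in\sW^\circ\times_BE;\ \eta|_{T_x}=0\}.
$$
It is smooth and irreducible, of the same dimension $g+2$ as the total space of $E$. Its non-empty fibres $\Lambda_b$ are smooth and irreducible as well. On $\Lambda_b$ one has
\begin{equation}\label{eqga.1}
\langle\eta,dx\rangle=0.
\end{equation}
By Ueno's theorem $W_b$ is of general type if and only if its stabilizer in $A_b$ is finite. The following lemma is known (see \cite{Wei}), and we recall the argument.

\begin{lemma}\label{ga.1}
The Gauss map $\Lambda\to E$ is dominant.
\end{lemma}

\begin{proof}
Let $b$ be general, and assume that the closure $Q$ of the image of $\Lambda_b$ has codimension $e>0$ in $E_b$. The fibre over a general point $\eta\in Q$ is a smooth $e$-dimensional subvariety of $W_b$. The exterior derivative of (\ref{eqga.1}) shows that its tangent spaces annihilate $T_\eta Q$. So they are all equal to the annihilator of $T_\eta Q$, and the closures of the components of the fibre are translates of abelian subvarieties. These translates cover a dense open subset of $W_b$. Since $A_b$ has only countably many abelian subvarieties, one of positive dimension stabilizes $W_b$, a contradiction.
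\end{proof}

Let $E^\circ\subset E$ be a dense Zariski open subset over which the Gauss map is finite and \'etale, say of degree $d$, and let $\Lambda^\circ$ be its preimage. Define a real analytic function on $\Lambda$ by
$$
\beta(x,\eta)=\langle\eta,\vartheta(v)\rangle,
$$
where $v$ is a tangent vector of $\sW^\circ$ at $x$ over $\partial_t$. Two such vectors differ by an element of $T_x$, so the choice of $v$ does not matter.

Locally on $E^\circ$ the sheets of $\Lambda^\circ$ are given by holomorphic maps $x_1,\ldots,x_d$ to $\sW^\circ$. We lift them to maps $z^1,\ldots,z^d$ to $L$. By (\ref{eqab.1}) the branches of $\beta$ are
\begin{equation}\label{eqga.2}
\beta_i(s,t,\eta)=\langle\eta,\vartheta(\partial_tx_i)\rangle
=\langle\eta,\partial_tz^i\rangle-\langle\eta_2,R_t(z^i_2)\rangle.
\end{equation}

\begin{proposition}\label{ga.2}
Locally the functions $\beta_i$ only depend on $t$ and $\eta_2$.
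\end{proposition}

\begin{proof}
By continuity it is enough to treat a general $t$. We fix it, and we restrict all bundles to $Y\times\{t\}$.

An ample bundle on a complex curve becomes globally generated on some finite covering \cite{BP}. On a covering of $Y$ of large degree, the pullback of $\bar E_1$ is the tensor product of an ample bundle and an invertible sheaf of degree one (or it is zero). Applying \cite{BP} to both factors one finds a finite covering $\rho:\bar C\to Y$ such that $\Sigma=H^0(\bar C,\rho^*\bar E_1)$ generates the $1$-jets of $\rho^*\bar E_1$ at a general point. Put $C=\rho^{-1}(U)$.

Over a disc in $C$ trivialize $\rho^*E_2$ by parallel transport. For $\lambda=(\sigma,\eta_2)$, with $\sigma\in\Sigma$ and $\eta_2$ a flat section, consider the holomorphic curve $e_\lambda(c)=(\sigma(c),\eta_2)$ in $E$. For almost all $\lambda$ it lies in $E^\circ$ outside of a discrete set, and there we define
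$$
u_\lambda=\sum_{i=1}^d|\beta_i\circ e_\lambda|^2.
$$
Along $e_\lambda$ the first term on the right of (\ref{eqga.2}) is holomorphic. The second one is a constant $\R$-linear function of a holomorphic map. So $\beta_i\circ e_\lambda$ is harmonic, and
\begin{equation}\label{eqga.3}
\Delta u_\lambda=2\sum_{i=1}^d|\nabla(\beta_i\circ e_\lambda)|^2\geq0.
\end{equation}

Let $K$ be the product of a ball in $\Sigma$ and of a ball around zero for the Hodge norm of $\eta_2$. In the definition of $\beta$ one can take $v=a_*\xi$, with $\xi$ as in Lemma \ref{ab.3}. The sections $\sigma$ are bounded on $\bar C$. The same holds for $\eta_2$, since $E_2$ is unitary with trivial local monodromy. Hence $u_\lambda$ is bounded, uniformly for $\lambda\in K$ and for all discs in $C$. In particular it extends to a subharmonic function across the discrete set.

The monodromy of $E_2$ preserves $K$ and its Lebesgue measure. Therefore
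$$
\Psi=\int_Ku_\lambda\,d\lambda
$$
is a well defined bounded function on $C$, with $\Delta\Psi\geq0$ in the sense of distributions. Since $C$ is the complement of a finite set in a compact curve, $\Psi$ is constant almost everywhere. Then $\Delta u_\lambda=0$ for almost all $\lambda\in K$. By (\ref{eqga.3}) and by continuity, the $\beta_i$ are locally constant along all the curves $e_\lambda$, for $\lambda$ in $K$, and hence for all $\lambda$.

By the choice of $\Sigma$, at a general point of $E^\circ$ the tangents to these curves span all the directions of $s$ and $\eta_1$. So the derivatives of $\beta_i$ in these directions are zero.
\end{proof}

\section{The proof of Theorems \ref{in.2}, \ref{in.4} and \ref{in.5}}\label{pr}

Choose a bidisc $D=D_U\times D_T$ in $B$ with coordinates as in Section \ref{ab}, and a ball $O\subset\C^g$, such that $D\times O\subset E^\circ$ and such that $W_b$ is of general type for $b\in D$. The $x_i$ and $\beta_i$ are defined on $D\times O$. Write $i\sim j$ if $\beta_i=\beta_j$. By Proposition \ref{ga.2} the $\beta_i$ do not depend on $s$. After shrinking $D_T$ we may assume, for each $b\in D$, that $\beta_i$ and $\beta_j$ agree on $\{b\}\times O$ only if $i\sim j$.

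Fix $b\in D$. The covering $\Lambda^\circ_b\to E^\circ_b$ is connected, and by analytic continuation its monodromy respects the relation $\sim$. So all equivalence classes have the same number $k$ of elements, and they are the sheets of an intermediate covering
$$
\Lambda^\circ_b\longrightarrow Z_b\longrightarrow E^\circ_b.
$$
By Riemann's existence theorem both maps are finite \'etale morphisms of algebraic varieties. The points of $Z_b$ can be identified with the germs obtained from $\beta_1(b,\cdot)$ by analytic continuation along paths in $E_b^\circ$. Adding up the points $x$ in a fibre of $\Lambda^\circ_b\to Z_b$ defines a morphism $\tau_b:Z_b\to A_b$.

\begin{proposition}\label{pr.1}
For $b\in D$ there are a unique endomorphism $p''$ of $A_b$ and a point $c\in A_b$ with
\begin{equation}\label{eqpr.1}
\sum_{j\sim i}x_j=p''(x_i)+c
\end{equation}
on $\{b\}\times O$, for all $i$. Writing $p'=k-p''$, one has $p'\circ p''=0$ and
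$$
T_x=p'(T_x)\oplus p''(T_x)\quad\mbox{for all }x\in\sW^\circ_b.
$$
\end{proposition}

\begin{proof}
The composite $\Lambda_b^\circ\to Z_b\to A_b$ is a rational map from a vector bundle over $\sW_b^\circ$ to an abelian variety. It is constant on the fibres, so it comes from a rational map on $W_b$. Its pullback to $F_b$ is a morphism $F_b\to A_b$. By the universal property of the Albanese map this morphism is of the form $p''\circ a+c$, which gives (\ref{eqpr.1}). Each $x_i$ maps $\{b\}\times O$ submersively onto an open subset of $\sW_b^\circ$, and $W_b$ generates $A_b$. So $p''$ is unique.

Summing (\ref{eqpr.1}) over all $i$ in one class, one finds
$$
k\cdot(p''(x_i)+c)=p''(p''(x_i)+c)+k\cdot c.
$$
So $p'\circ p''$ is constant on $W_b$, and hence zero.

By (\ref{eqga.1}) one has $\langle\eta,dx_j\rangle=0$ on $\{b\}\times O$ for all $j$. With (\ref{eqpr.1}) this gives $\langle\eta,p''(dx_i)\rangle=0$. Thus $\eta$ annihilates $p''(T_x)$ for all $(x,\eta)$ in an open subset of $\Lambda_b$, and hence for all $(x,\eta)\in\Lambda_b$. This means that $p''(T_x)\subset T_x$. Since $p'/k$ and $p''/k$ are complementary projectors of $L_b$, the last assertion follows.
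\end{proof}

\begin{proof}[Proof of Theorem \ref{in.5}]
Given an endomorphism of $\Gamma$, consider the set of $b\in D$ for which it is complex linear and satisfies (\ref{eqpr.1}) for some $c$. These sets are closed, and countably many of them cover $D$. By Baire's theorem we may shrink $D$ and assume that $p''$ is an endomorphism of $\sA|_D$. Then $c$ is a holomorphic section.

Let $\sA'$ and $\sA''$ be the images of $p'$ and $p''$, and define $\phi:\sA|_D\to\sA'$ by
$$
\phi(x)=p'(p'(x)-c)=k\cdot p'(x)-p'(c).
$$
Put $W'_b=\phi(W_b)$ and $W''_b=p''(W_b)$. Up to a translation $(\phi,p''):A_b\to A'_b\times A''_b$ is an isogeny. By Proposition \ref{pr.1} one has $\dim W_b=\dim W'_b+\dim W''_b$, so $W_b$ is mapped onto $W'_b\times W''_b$. In particular both factors have finite stabilizers, and they generate $A'_b$ and $A''_b$. It remains to prove the following two claims.

\begin{claim}\label{pr.2}
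Up to isomorphisms and translations, $W''_{s,t}\subset A''_{s,t}$ is independent of $s$.
\end{claim}

Fix $t$ and $s_0$. The set $E^\circ_{s,t}\cap E^\circ_{s_0,t}$ is Zariski open in $\C^g$. Over it both $Z_{s,t}$ and $Z_{s_0,t}$ are the space of analytic continuations of the same germ $\beta_1$. So they are birational. If $\bar Z$ is a smooth compactification of $Z_{s_0,t}$, then $\tau_{s,t}$ defines a morphism $\bar Z\to A_{s,t}$. By (\ref{eqpr.1}) its image is a translate of $W''_{s,t}$.

The group $H_1(\bar Z,\Z)$ is generated by finitely many loops in $Z_{s_0,t}$, based at a point over $O$. For $s$ close to $s_0$ they lie over $E^\circ_{s,t}$, and their images under $\tau_{s,t}$ depend continuously on $s$. So the induced map $H_1(\bar Z,\Z)\to\Gamma$ is constant near $s_0$. Therefore the surjections $\Alb(\bar Z)\to A''_{s,t}$ have the same kernel, and the claim follows.

\begin{claim}\label{pr.3}
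Up to isomorphisms, $W'_{s,t}\subset A'_{s,t}$ is independent of $t$.
\end{claim}

By (\ref{eqpr.1}) one has $p'(x_i)-c=k\cdot x_i-\sum_{j\sim i}x_j$. Differentiating with respect to $t$ one obtains
$$
\big\langle\eta,\ p'(\vartheta(\partial_tx_i))-\vartheta(\partial_tc)\big\rangle=k\cdot\beta_i-\sum_{j\sim i}\beta_j=0.
$$
For a tangent vector $v$ of $\sW^\circ$ at $x$ over $\partial_t$ put $w=p'(\vartheta(v))-\vartheta(\partial_tc)$. Since $p'(T_x)\subset T_x$, the number $\langle\eta,w\rangle$ only depends on $(x,\eta)\in\Lambda_b$. It is real analytic and vanishes on an open subset, hence everywhere. So $w\in T_x$. Now $\vartheta(\phi_*v)=p'(w)$, and the vector $v-w/k$ is mapped by $\phi$ to a vector tangent to the Betti foliation.

Fix $s$, and consider the closed analytic set $\sW'=\phi(\sW|_{\{s\}\times D_T})$. We have seen that the Betti foliation is tangent to $\sW'$ on a dense subset, hence on its smooth locus. The leaves are holomorphic discs, so $\sW'$ is a union of leaves. In other words, if we regard the $A'_{s,t}$ as a fixed real torus with complex structures $J_t$, then $W'=W'_{s,t}$ is a fixed subset.

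We show that $J_t$ is constant. Fix $J=J_{t_0}$, and use it as the complex structure. On a dense open subset of $W'$ the tangent spaces $T_xW'$ are stable under $J$ and $J_t$, hence under the antilinear map $N=J_t+JJ_tJ$. Let $u$ be a local holomorphic vector field on $W'$ and $\zeta$ a local holomorphic conormal field. The function $\langle\zeta(x),N(u(y))\rangle$ is holomorphic in $x$ and antiholomorphic in $y$. It vanishes for $x=y$, hence identically. The vectors $u(y)$ span the Lie algebra of the torus, since $W'$ generates it. So the image of $N$ lies in all the $T_xW'$, and thus in the Lie algebra of the stabilizer of $W'$. The stabilizer is finite, so $N=0$.

This says that $J_t$ commutes with $J$. Then $J_tJ$ is an involution. It depends continuously on $t$ and it equals $-1$ for $t=t_0$. So $J_t=J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{in.4}]
The condition (A) is open. If it holds for $F_b$, the map from $F_b$ to the normalization $\hat W_b$ of $W_b$ is \'etale or birational, and $W_b$ is of general type. So Theorem \ref{in.5} applies. We keep the notations from its proof, assume that (A) holds over $D$, and lift $D$ to $\tilde B=\tilde U\times\tilde T$.

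For $b\in D$ the variety $W_b$ is a component of the preimage of $W'_b\times W''_b$ under an \'etale map. Hence $\hat W_b\to\hat W'_b\times\hat W''_b$ is finite and \'etale. Fix $b_0\in D$. Every connected finite \'etale covering of a product is dominated by a product of such coverings. So there are finite \'etale coverings $G'$ of $\hat W'_{b_0}$ and $G''$ of $\hat W''_{b_0}$ such that $G'\times G''$ is birational to a finite \'etale covering $\tilde F$ of $F_{b_0}$. Both $G'$ and $G''$ are of general type. Let $F'$ and $F''$ be their canonical models \cite{BCHM}. Since $\tilde F$ is its own canonical model, $\tilde F\cong F'\times F''$.

As $\tilde B$ is contractible, $\tilde F$ extends to a finite \'etale covering of $V\times_B\tilde B$, with fibres $\tilde F_b$. By \cite[Theorem 1.1]{BHPS}, taking products defines a finite \'etale map from the product of the connected components of the moduli stacks containing $F'$ and $F''$ to the component containing $F'\times F''$. Since $\tilde B$ is simply connected, there are holomorphic families $F'_b$ and $F''_b$ over $\tilde B$ with $\tilde F_b=F'_b\times F''_b$. Both factors are smooth and canonically polarized.

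The map $\tilde F_b\to A'_b$ is zero on $H_1(F''_b,\Z)$ for $b=b_0$, and hence for all $b\in D$. So it factors through a surjection $F'_b\to\hat W'_b$. In the same way one gets $F''_b\to\hat W''_b$. The product of these two maps is generically finite, and it is \'etale over the complement of a subset of codimension two. So the same holds for each of them. By the purity of the branch locus, $F''_b$ is birational to an \'etale covering of the smooth locus of $\hat W''_b$.

By Claim \ref{pr.2}, for fixed $t\in D_T$ the manifolds $F''_{s,t}$, with $s\in D_U$, therefore lie in countably many isomorphism classes. Their moduli map is holomorphic, so it is independent of $s$ on $D$, and then on $\tilde B$. In the same way Claim \ref{pr.3} shows that $F'_{s,t}$ is independent of $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{in.2} and Corollary \ref{in.3}]
First note that a canonically polarized manifold $G$ is an \'etale covering of only countably many manifolds. Indeed, each of them is the quotient of an \'etale covering of $G$ by a subgroup of its finite automorphism group.

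Let $\sV\to U\times T$ be a deformation of $V$. Apply Theorem \ref{in.4} over affine open subsets of $U$ and $T$, the latter containing $t_0$. If $F''_{t_0}$ had positive dimension, it would be a constant factor of $V$. So $F'_s$ is an \'etale covering of $F_{s,t}$ for all $t$. By the remark just made, the moduli map of $\sV$ is independent of $t$.

The scheme $I={\rm Isom}_{U\times T}(V\times T,\sV)$ is finite and unramified over $U\times T$. Let $U_0\subset U$ be a dense open set on which the order of ${\rm Aut}(F_s)$ is constant. Over $U_0\times T$ the fibres of $I$ have constant cardinality, so $I$ is an \'etale covering there. It has a section over $U_0\times\{t_0\}$, hence over each $U_0\times\{t\}$. Since $I$ is finite, this section extends to $U\times\{t\}$. So $V$ is rigid.

By \cite[Theorem 1.6]{KL} the families of canonically polarized manifolds over $U$ with a given Hilbert polynomial form finitely many deformation types. Two families of the same type are joined by a chain of deformations over curves. So a rigid family is the only member of its type, and the finiteness follows.

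For Corollary \ref{in.3} it suffices to show that no finite \'etale covering $\tilde F$ of $F$ is a product of two manifolds of positive dimension. For then a family with a constant factor is isotrivial, again by the first remark. In a) the bundle $\Omega^1_{\tilde F}$ is ample, which excludes a product. In b) we may assume that $\dim F\geq2$. By the Lefschetz theorem $\tilde F$ is again a complete intersection of ample divisors, in its Albanese variety. If $\tilde F=F'\times F''$, its normal bundle has a non-zero direct factor which is pulled back from $F'$, namely the normal bundle of $F'$ in $\Alb(F')$. So it is not ample, a contradiction.
\end{proof}

\section{The proof of Theorem \ref{in.6}}\label{bi}

From now on $Y$ is a projective manifold of any dimension, and $\sH$ is an ample invertible sheaf on $Y$. We write $Y^\circ$ for an open subset whose complement has codimension at least two, and we shrink it when needed.

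The method of \cite{VZ1} and \cite{VZ2} iterates the Kodaira--Spencer map until its image lies in the kernel of the Higgs field of a cyclic covering (see \cite{BPW} for an analytic version). Le Potier's isomorphism \cite{LeP} will place the tangent sheaf itself in such a kernel. We need two lemmas.

\begin{lemma}\label{bi.1}
Let $\psi:Y'\to Y$ be a generically finite surjection of projective manifolds. Let $\sF$ and $\sF'$ be locally free sheaves on $Y$ and $Y'$, with a generically surjective map $\sF'\to\psi^*\sF$ over $\psi^{-1}(Y^\circ)$. If $\sF'$ is big, then so is $\sF$.
\end{lemma}

\begin{proof}
Choose $e$ such that $\psi_*\sO_{Y'}\otimes\sH^{e-1}$ is globally generated, and $\mu$ such that $S^\mu(\sF')\otimes\psi^*\sH^{-e}$ is generically generated. The trace map gives a generically surjective map $\bigoplus\psi_*\sO_{Y'}\otimes\sH^{e-1}\to S^\mu(\sF)\otimes\sH^{-1}$ over $Y^\circ$. The resulting sections extend to $Y$.
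\end{proof}

\begin{lemma}\label{bi.2}
Let $Z$ be a projective manifold of dimension $p+q$, let $\sL$ be ample on $Z$, and let $D\in|\sL^m|$. Let $\delta:\tilde Z\to Z$ be a log resolution of $D$, isomorphic over $Z\setminus D$. Assume that all multiplicities of $\delta^*D$ are smaller than $m$. If $Z'$ is a desingularization of the covering obtained by taking the $m$-th root out of $D$, then pullback and multiplication with the root define an injection
$$
H^q(Z,\Omega^p_Z\otimes\sL^{-1})\longrightarrow H^q(Z',\Omega^p_{Z'}).
$$
\end{lemma}

\begin{proof}
We may assume that $Z'$ dominates $\tilde Z$. Put $\tilde D=(\delta^*D)_{\rm red}$. The map factors through
$$
H^q(\tilde Z,\Omega^p_{\tilde Z}(\log\tilde D)\otimes\delta^*\sL^{-1}).
$$
By the assumption on the multiplicities, this group is an eigenspace in the $(p,q)$ part of the cohomology of the normalized cyclic covering of $\tilde Z$ (see \cite[\S3]{EV}). That covering has quotient singularities, so its cohomology injects into the one of $Z'$.

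By Serre duality it remains to show that
$$
H^p(\tilde Z,\Omega^q_{\tilde Z}(\log\tilde D)(-\tilde D)\otimes\delta^*\sL)\longrightarrow H^p(Z,\Omega^q_Z\otimes\sL)
$$
is surjective. The cone of $R\delta_*\Omega^q_{\tilde Z}(\log\tilde D)(-\tilde D)\to\Omega^q_Z$ is the Du Bois complex $\underline\Omega^q_{D_{\rm red}}$. The generalized Akizuki--Nakano theorem \cite[Expos\'e V]{GNPP} says that ${\mathbb H}^p(\underline\Omega^q_{D_{\rm red}}\otimes\sL)=0$ for $p+q>\dim D$, and this gives the surjectivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{in.6}]
By Lemma \ref{bi.1} we may replace $U$ by a finite \'etale covering. So we assume that $S$ has simple normal crossings and that $R^1f_*\Z$ has unipotent local monodromy.

We use the following facts for a family which is smooth outside of a simple normal crossing divisor, with a normal crossing preimage and with unipotent local monodromy. Outside of codimension two, the canonical extensions of its Hodge bundles are the higher direct images of the sheaves of relative logarithmic forms \cite{Ste}. A subbundle of such an extension which lies in the kernel of the Higgs field has a nef dual (\cite{Zuo1}, see also \cite{Bru}). In particular the canonical extension $\bar E$ of $f_*\Omega^1_{V/U}$ is nef.

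Extend $f$ to a morphism of projective manifolds $f:X\to Y$, with $\Delta=f^{-1}(S)$ a normal crossing divisor. Over $Y^\circ$ the sheaf $\Omega=\Omega^1_{X/Y}(\log\Delta)$ is locally free of rank $n$, and $f_*\Omega=\bar E$. The Kodaira--Spencer map
$$
T_Y(-\log S)\longrightarrow R^1f_*\Omega^\vee
$$
is injective, since the moduli map is generically finite. Let $\pi:P=\BP(\Omega)\to X$ be the projective bundle over $f^{-1}(Y^\circ)$, and write $\Omega^i_{P/Y}(\log)$ for the relative forms with logarithmic poles along $\pi^{-1}(\Delta)$.

The sheaves $R^j\pi_*(\Omega^i_{P/X}(-1))$ are zero, except for $i=j=n-1$, where one obtains $\Omega^\vee$. Filtering by the pullbacks of forms from $X$ one finds
\begin{equation}\label{eqbi.1}
R\pi_*\big(\Omega^i_{P/Y}(\log)(-1)\big)=
\begin{cases}\Omega^\vee[1-n]&\mbox{for }i=n-1,\\ 0&\mbox{for }i<n-1.\end{cases}
\end{equation}
So over $Y^\circ$ we have an injection
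\begin{equation}\label{eqbi.2}
T_Y(-\log S)\longrightarrow R^n(f\circ\pi)_*\big(\Omega^{n-1}_{P/Y}(\log)(-1)\big).
\end{equation}

Over a dense open set $U_0\subset U\cap Y^\circ$ the bundle $P$ embeds into $\BP(\bar E)$. For $r=\dim Y$ let $Q$ be the closure of the $r$-fold fibre product of $P|_{U_0}$ in the $r$-fold fibre product of $\BP(\bar E)$ over $Y$. Let $\sL$ be the tensor product of the $r$ tautological sheaves on $Q$. It is nef, and it is ample relative to $Y$.

\begin{claim}\label{bi.3}
The sheaf $\sL$ is big.
\end{claim}

The Hodge metric induces a metric with semi-positive curvature on $\sO_{\BP(\bar E)}(1)$ over $U$. The Hodge norms of local sections of $\bar E^\vee$ are bounded near $S$, so it extends to a singular metric with semi-positive curvature. The curvature form is the sum of the Fubini--Study form on the fibres and of a semi-positive form on the horizontal spaces of the Chern connection. Thus its null vectors are horizontal.

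Let $y\in U_0$ be general. For $x\in P_y$ let $K_x\subset T_yY$ be the space of vectors whose horizontal lift at $x$ is tangent to $P$. If a vector lies in all the $K_x$, its horizontal lift is a holomorphic section of $T_P|_{P_y}$. It projects to a holomorphic section of $T_V|_{F_y}$, so the Kodaira--Spencer class of the vector is zero. Hence $\bigcap K_x=0$, and there are $r$ points with $K_{x_1}\cap\cdots\cap K_{x_r}=0$. At $(x_1,\ldots,x_r)\in Q$ the curvature of $\sL$ is strictly positive. The volume of an invertible sheaf is at least the integral of the top power of the absolutely continuous part of any semi-positive curvature current \cite[Theorem 1.2]{Bou}. This proves the claim.

We omit pullbacks from the notation. By Claim \ref{bi.3} there is a divisor $D_1\in|\sL^N\otimes\sH^{-2}|$ on $Q$, for some $N$. Fix a log resolution of $D_1$ over $U_0$, and an integer $M$ larger than all multiplicities of $D_1$ on it. The sheaf $\sL^M\otimes\sH$ is ample. For $k$ large choose a general $D_2\in|(\sL^M\otimes\sH)^k|$. Then
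$$
D=k\cdot D_1+D_2\in|\sL^m\otimes\sH^{-k}|,\quad\mbox{where}\quad m=k\cdot(N+M).
$$
By Bertini's theorem, on a general fibre $Q_y=P_y^r$ the divisor $D$ satisfies the assumption of Lemma \ref{bi.2}.

Choose a generically finite surjection $\psi:Y'\to Y$, with $Y'$ a projective manifold, such that $\psi^*\sH=\sM^{N+M}$ for an invertible sheaf $\sM$. On the main component of $Q\times_YY'$ the divisor $D$ belongs to $|(\sL\otimes\sM^{-1})^m|$. Let $h:Z\to Y'$ be a desingularization of the corresponding cyclic covering. The $m$-th root is a map $\sL^{-1}\otimes\sM\to\sO_Z$. After replacing $Y'$ by a further alteration and blowing up $Z$, we may assume that:
\begin{enumerate}
\item[i.] $h$ is smooth outside of a simple normal crossing divisor $S'\supset\psi^{-1}(S)$, the preimage of $S'$ has normal crossings, and the local monodromy is unipotent.
\item[ii.] Over $Y^\circ$ the $r$ projections $\rho_i:Z\to P$ are morphisms.
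\end{enumerate}
Over $Y^\circ$ the map $\bar E\to\rho_i^*\sO_P(1)$ factors through the $i$-th tautological quotient of $\bar E$, since it does so generically. Hence $\sL\subset\bigotimes_i\rho_i^*\sO_P(1)$.

Put $p=r(n-1)$ and $q=rn$, so that $p+q=\dim Q_y$. Let $H^{p,q}$ be the canonically extended Hodge bundle of $h$. Pull back the classes in (\ref{eqbi.2}) by the $\rho_i$, take their cup product, and multiply with the root. This defines a map
\begin{equation}\label{eqbi.3}
\psi^*T_Y(-\log S)^{\otimes r}\otimes\sM\longrightarrow H^{p,q},
\end{equation}
first outside of a subset of codimension two in $\psi^{-1}(Y^\circ)$, and then on all of $\psi^{-1}(Y^\circ)$. By the K\"unneth formula and Lemma \ref{bi.2} it is injective.

Pullback, and multiplication with a section defined on the total space, commute with the cup product with the Kodaira--Spencer classes. So at a general point the composite of (\ref{eqbi.3}) with the Higgs field, in any tangent direction, factors through
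$$
H^{q+1}(P_y^r,\Omega^{p-1}_{P_y^r}\otimes\sL^{-1}).
$$
Each term in the K\"unneth decomposition of this group has a factor of form degree less than $n-1$. By (\ref{eqbi.1}) the group is zero. Thus the image of (\ref{eqbi.3}) lies in the kernel of the Higgs field.

The canonical extensions are compatible with pullback. So after blowing up $Y'$ we may assume that this image is contained in a subbundle $\sN\subset H^{p,q}$ of the same rank. Then $\sN^\vee$ is nef. Since $\sM$ is big, $\sN^\vee\otimes\sM$ is big as well. The dual of (\ref{eqbi.3}) gives a generically surjective map
$$
\sN^\vee\otimes\sM\longrightarrow\psi^*\Omega^1_Y(\log S)^{\otimes r}
$$
over $\psi^{-1}(Y^\circ)$. By Lemma \ref{bi.1} the sheaf $\Omega^1_Y(\log S)^{\otimes r}$ is big. Its $\mu$-th symmetric power maps onto $S^{r\mu}(\Omega^1_Y(\log S))$, so $\Omega^1_Y(\log S)$ is big.
\end{proof}

\end{document}
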